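\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hmargin=1.08in,vmargin=1.00in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\Lip}{\mathrm{Lip}}
\allowdisplaybreaks[1]

\title[From the disk to regular polygons]{Regular polygons with many sides
inherit the nondegenerate isoperimetric inequalities of the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
Let $\cJ$ be an analytic function of finitely many Dirichlet, Neumann, Robin or
Steklov eigenvalues, the area and the perimeter. If the disk is the unique
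nondegenerate minimizer of $\cJ$ among convex domains, and minimizing sequences
converge to it, then for all large $N$ the regular $N$-gon is the unique minimizer
among convex polygons with at most $N$ sides. The proof uses only analyticity,
rotation invariance and a second-order expansion at the disk. For convex polygons
with many sides, this answers Oudet's Steklov question in the hyperbolic plane and on
the sphere. It also gives polygonal forms of the inequalities of Freitas--Laugesen
and Szeg\H{o} and of Rayleigh's conjecture for the clamped plate.
\end{abstract}
\maketitle

\section{Introduction}
Let $D$ be a geodesic disk in the Euclidean plane, the hyperbolic plane, or the unit
sphere. Fix one of two measures of \emph{size}, area or perimeter, and let $\cK$ be
the class of bounded convex domains with the same size as $D$. On the sphere, $D$ and
each member of $\cK$ must have closure in an open hemisphere. Write $L(\Omega)$ for
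the perimeter and $R_N\in\cK$ for the regular $N$-gon.

P\'olya and Szeg\H{o} \cite{PS} conjectured that $R_N$ takes over the role of the disk
in the Faber--Krahn and Saint-Venant inequalities when only $N$-gons compete. Oudet
\cite[Problem~4.6]{AIM} raised the same question for the first positive Steklov
eigenvalue $\sigma_1$. Behind these problems is a general one: does optimality of the
disk by itself imply optimality of the regular polygon? We show that it does for large
$N$, provided the disk is nondegenerate.

Use a projective chart centered at the center of $D$, so that geodesics are straight,
and scale it so that $D$ is the unit disk. For a small Lipschitz function $v$ on
$\T=\R/2\pi\Z$, let $\Omega_v$ be the dilate of
$\{re^{i\theta}:r(1+v(\theta))<1\}$ that has the size of $D$. The circle $\T$ carries
its invariant probability measure, and
\[
 \|v\|_\Lip=\|v\|_\infty+\|v'\|_\infty,\qquad
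 \|v\|_{1/2}^2=\sum_{n\in\Z}(1+|n|)|\hat v_n|^2 .
\]
A real function $F$, defined near $0$ in $\Lip(\T;\R)$ and invariant under rotations of
$\T$, is \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)] The function $(\xi,v)\mapsto F(v\circ(\mathrm{id}+\xi)^{-1})$ has a bounded
holomorphic extension to a ball about $0$ in $\Lip(\T;\mathbb C)^2$.
\item[(A2)] $F(v)=F(0)+\mathrm{const}\cdot\hat v_0+Q(v)+\cR(v)$, where
$Q(v)=\sum_nq_{|n|}|\hat v_n|^2$ and
\begin{equation}\label{rem}
 |\cR(v)|\le C\big(\|v\|_\Lip\|v\|_{1/2}^2+\|v\|_2\|v'\|_4^2+\|v'\|_4^4\big).
\end{equation}
\item[(A3)] There is an asymptotic expansion $q_n\sim\sum_{k\ge0}c_kn^{2-k}$ as
$n\to\infty$.
\end{enumerate}
It is \emph{nondegenerate} if $q_n\ge cn$ for all $n\ge2$ and some $c>0$.
By Theorem~\ref{admissible}, admissibility is automatic for the usual spectral
functionals.

\begin{theorem}\label{main}
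Let $\cJ:\cK\to\R$ be invariant under isometries. Assume the following.
\begin{enumerate}
\item[(H1)] If $\limsup_k\cJ(\Omega_k)\le\cJ(D)$, then $\Omega_k\to D$ in the Hausdorff
distance, up to isometries.
\item[(H2)] There is a nondegenerate admissible $F$ such that $\cJ(\Omega_v)\ge F(v)$
for all small $v$ with $\Omega_v$ convex, with equality if $v$ has period $2\pi/n$ for
some $n\ge3$.
\end{enumerate}
Then there is $N_0$ such that, for $N\ge N_0$, every polygon $P\in\cK$ with at most $N$
sides satisfies
\[
 \cJ(P)\ge\cJ(R_N),
\]
and equality forces $P$ to be congruent to $R_N$. Moreover,
\begin{equation}\label{asym}
 \cJ(R_N)=\cJ(D)+\frac{2\zeta(2)c_0}{N^2}+\frac{2\zeta(3)c_1}{N^3}+O(N^{-4}).
\end{equation}
\end{theorem}

For a smooth functional one takes $F(v)=\cJ(\Omega_v)$. The inequality in (H2) allows
for eigenvalues such as $\sigma_1$, which are double at the disk.

Let $\lambda_1(\Omega;\alpha)\le\lambda_2(\Omega;\alpha)\le\cdots$ be the eigenvalues of
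$-\Delta$ with $\partial_\nu u+\alpha u=0$, and put $\mu_k=\lambda_{k+1}(\Omega;0)$.
The fundamental tone of the clamped plate is
$\Gamma(\Omega)=\min_{u\in H^2_0(\Omega)}\int(\Delta u)^2/\int u^2$.

\begin{theorem}\label{applications}
In each of the following cases, for all sufficiently large $N$, the stated inequality
holds for every convex polygon $P\in\cK$ with at most $N$ sides, with equality only when
$P$ is regular.
\begin{enumerate}
\item[(i)] In each of the three geometries, at fixed area or at fixed perimeter,
$\sigma_1(P)\le\sigma_1(R_N)$.
\item[(ii)] In the Euclidean plane at area $\pi$, for fixed $a$,
\[
\begin{aligned}
 \lambda_2\big(P;2\pi a/L(P)\big)&\le\lambda_2\big(R_N;2\pi a/L(R_N)\big)&&(-1<a<1),\\
 \lambda_2(P;a)&\le\lambda_2(R_N;a)&&(-1<a\le0).
\end{aligned}
\]
\item[(iii)] In the Euclidean plane at fixed area,
$\mu_1(P)^{-1}+\mu_2(P)^{-1}\ge\mu_1(R_N)^{-1}+\mu_2(R_N)^{-1}$.
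\item[(iv)] In the Euclidean plane at fixed area, $\Gamma(P)\ge\Gamma(R_N)$.
\end{enumerate}
\end{theorem}

The corresponding inequalities for the disk are due to Weinstock \cite{W}, Freitas and
Laugesen \cite{FL1,FL2}, Szeg\H{o} \cite{Sz}, and Nadirashvili \cite{Na} and Ashbaugh
and Benguria \cite{AB}.

Several Euclidean polygonal problems have recently been solved, each by a method adapted
to its equation. Luo and Xie \cite{LX} proved
\[
 \sqrt{|P|}\,\sigma_1(P)\le\sqrt{|R_N|}\,\sigma_1(R_N)\qquad(N\ge5)
\]
for simple polygons by transplanting eigenfunctions sector by sector, and they treated
$\mu_1$ in \cite{LXN}. Cheng and Zhang \cite{CZ} proved
$L(P)\sigma_1(P)\le L(R_N)\sigma_1(R_N)$ for all simple polygons and $N\ge3$. Thus the
Euclidean case of (i) and the case $a=0$ of (ii) are known. The Robin family in (ii)
connects them, since $\lambda_2(\Omega;-\sigma_1(\Omega))=0$. The Dirichlet and torsion
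conjectures were settled by Wang \cite{Wang}, Li \cite{Li}, and Bogosel, Bucur and
Fragal\`a \cite{BBF}. For $\sigma_1$ at perimeter $2\pi$, formula \eqref{asym} agrees
with the expansion $\sigma_1(R_N)=1-2\zeta(3)N^{-3}+O(N^{-4})$ of \cite{CGHLY}.

The closest earlier work is by Cheng, Gui, Hu and Li \cite{CGHL}, who treated the first
Dirichlet eigenvalue of convex polygons with many sides. They encode a polygon by an
atomic measure and prove a sharp Fourier inequality with weights $|n|^{-3}$. They then
control the nonlinear terms by the defect in that inequality, using common coordinates
and cyclic cancellation. We follow this outline. The new points are that the Fourier
inequality holds for every nondegenerate second variation, and that the nonlinear terms
can be controlled without using any equation.

Theorem~\ref{main} concerns convex polygons only, and we do not compute $N_0$. It
therefore does not contain the results for simple polygons quoted above. Some threshold
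is unavoidable at this generality. At Euclidean area $\pi$, with $z_\Omega$ the
centroid and $m\ge4$, the functional
\[
 L(\Omega)+\Lambda\Big|\int_\Omega(z-z_\Omega)^m\,dx\Big|^2
\]
satisfies (H1) and (H2) for every $\Lambda\ge0$, but for large $\Lambda$ it is smaller
on $R_{m-1}$ than on $R_m$.

\medskip
\noindent\textit{Main ideas of the proof.}
If $\Omega_v$ is a convex $N$-gon, then $v''+v+1$ is a positive measure with $N$ atoms.
Section~\ref{sec:quadratic} defines a defect $E$, in which one misplaced vertex costs
about one unit. It proves
\[
 Q(v)-Q(v_N)\ge c_*N^{-4}E ,
\]
where $v_N$ is the profile of $R_N$. We write the symbol of $Q$ as a superposition of
Poisson kernels, up to a small error, and use a polynomial minorant of each kernel. This
is in the spirit of the linear programming bounds of Cohn and Kumar \cite{CK}.

Estimate \eqref{rem} disposes of large $E$. For bounded $E$ it gives only
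$\cR=O(N^{-4})$, the size of a single defect. Section~\ref{sec:remainder} obtains the
missing gain from symmetry. After a change of parameter, $v$ is a perturbation $X$ of
$v_N$ that is very small on all but a few sides. One can then add $H\approx N^{1/10}$
rotated copies $\tau_kX$ without essentially increasing the uniform norm. If $f_m$ is the
term of degree $m\ge2$ in the remainder and the $\omega_k$ are independent random $m$th
roots of unity, then
\[
 f_m(X)=\frac1H\,\mathbb E\,f_m\Big(\sum_{k=1}^H\omega_k\tau_kX\Big).
\]
Such averages were used by Aron and Globevnik \cite{AG} for polynomials on $c_0$. Here
they improve Cauchy's estimate by a power of $N$. Section~\ref{sec:main} proves the two
theorems, using the second variations computed in Appendix~\ref{app}.

\section{The second variation on convex polygons}\label{sec:quadratic}

The regular polygon minimizes every nondegenerate second variation, with a gap that
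controls the positions and weights of its vertices.

In this section and the next, $F$ is admissible and nondegenerate, and $N$ is large.
Constants implicit in $\lesssim$ do not depend on $N$ or on the polygon. An
\emph{$N$-profile} is a real function $v$ with $\hat v_0=\hat v_{\pm1}=0$ such that
\[
 \mu:=v''+v+1=\frac1N\sum_{j=0}^{N-1}a_j\delta_{\theta_j},\qquad a_j\ge0,\qquad
 \theta_0<\dots<\theta_N=\theta_0+2\pi .
\]
The $\theta_j$ are the directions of the vertices, and zero weights allow fewer than $N$
sides. The measure $\mu$ has mass one, $v'$ jumps by $2\pi a_j/N$ at $\theta_j$, and
$\hat\mu_n=(1-n^2)\hat v_n$ for $n\ne0$. The regular profile has $a_j=1$ and
$\theta_j=t_j:=2\pi j/N$. It is
\[
 v_N(\theta)=\sum_{k\ne0}\frac{e^{ikN\theta}}{1-k^2N^2}.
\]
Indices are taken modulo $N$. Put $x_j=N(\theta_{j+1}-\theta_j)/(2\pi)$ and define
\begin{equation}\label{defect}
 E=N^4\sum_{0<|n|\le N/2}\frac{|\hat\mu_n|^2}{|n|^3}+\sum_j(a_j-1)^2
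 +\sum_ja_ja_{j+1}\frac{\sin^2(\pi x_j)}{x_j^2(1+x_j^2)} .
\end{equation}
Since $x_j>0$ and $\sum x_j=N$, we have $E=0$ exactly for the rotations of $v_N$.

\begin{theorem}[Quadratic comparison]\label{quadratic}
There is $c_*>0$ such that, for large $N$, every $N$-profile satisfies
$Q(v)-Q(v_N)\ge c_*N^{-4}E$.
\end{theorem}

\begin{lemma}\label{apriori}
Put $e=N^{-4}E$, $A=N^{-4}+e$ and $B=N^{-3}+e$. Then
$e\lesssim\min\{1,\|v\|_{1/2}^2+N^{-2}\}$ and
\[
 \sup_I\big|\mu(I)-|I|\big|+\|v\|_\Lip\lesssim A^{1/4},\quad
 \|v\|_2\lesssim A^{1/2},\quad \|v\|_{1/2}\lesssim B^{1/2},\quad
 \|v'\|_2\lesssim B^{1/3},
\]
where $I$ ranges over arcs and $|I|$ is normalized length.
\end{lemma}

\begin{lemma}\label{gaps}
If $E\le E_1$, then $\sum_j(x_j-1)^2\lesssim E$ for large $N$, with constants depending
on $E_1$.
\end{lemma}

We use the Fej\'er kernel
\[
 K_M(\theta)=\sum_{|n|<M}\Big(1-\frac{|n|}M\Big)e^{in\theta}
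 =\frac{\sin^2(M\theta/2)}{M\sin^2(\theta/2)}
 \lesssim\frac M{1+M^2\theta^2}\qquad(|\theta|\le\pi).
\]
For a real measure $\nu$ and $k\in\Z$, its positivity gives the standard bound
\begin{equation}\label{block}
 \sum_{|n|<M}\Big(1-\frac{|n|}M\Big)|\hat\nu_{n+k}|^2
 \le\iint K_M(x-y)\,d|\nu|(x)\,d|\nu|(y).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{apriori}]
The last two sums in \eqref{defect} are $O(N^2)$, and $|\hat\mu_n|\le1$. This gives the
bound on $e$. Let $1\le M\le N/2$. For $\nu=\mu$ the right side of \eqref{block} is at
most $1+M^3e$. Summing over blocks of frequencies gives
\[
 \sum_{|n|>M}|n|^{-p}|\hat\mu_n|^2\lesssim M^{-p}(1+M^3e)\qquad(p=2,3,4).
\]
The choice $M=\lfloor N/2\rfloor$ bounds $\|v\|_2$ and $\|v\|_{1/2}$. We also get
$\|v'\|_2^2\lesssim M^{-2}+Me$, where we take $M\asymp B^{-1/3}$. The
Erd\H{o}s--Tur\'an inequality \cite[Chapter~1]{Mo} and Cauchy--Schwarz give
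\[
 \sup_I\big|\mu(I)-|I|\big|\lesssim\frac1M+\sum_{n=1}^M\frac{|\hat\mu_n|}n
 \lesssim\frac1M+M\sqrt e ,
\]
where we take $M\asymp A^{-1/4}$. Integration of $v''=\mu-1-v$ now bounds $\|v\|_\Lip$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{gaps}]
By Lemma~\ref{apriori}, $x_j\lesssim1$, and every arc of length $O(1/N)$ has mass
$O(1/N)$. Let $\epsilon_j\le1$ be the distance from $x_j$ to $\{1,2,\dots\}$. The $j$th
term of the last sum in \eqref{defect} is $\gtrsim\epsilon_j^2$ unless $a_j<1/2$ or
$a_{j+1}<1/2$. Hence $\sum\epsilon_j^2\lesssim E$. It remains to show that only $O(E)$
indices have $x_j>3/2$.

Fix a large integer $\ell$ and then a small $\eta>0$. All but $O(\ell E/\eta^2)$ indices
$j$ satisfy
\[
 |a_i-1|+\epsilon_i\le\eta\qquad(|i-j|\le\ell).
\]
Take such a $j$ with $x_j>3/2$, and put $\theta_*=\theta_j+2\pi/N$. The points
$\theta_i$ with $|i-j|\le\ell$ lie within $2\pi\ell\eta/N$ of distinct points of the
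lattice $\theta_j+2\pi\Z/N$, none of which is $\theta_*$.

Let $M=\lfloor N/2\rfloor$. The mean of a translate of $K_M$ over the full lattice is
one. For $|\theta-\theta_*|\le1/N$, the missing point contributes at least $1/3$ to the
mean of $K_M(\theta-\cdot)$. The atoms with $|i-j|>\ell$ contribute $O(1/\ell)$ to
$K_M*\mu(\theta)$. Since $|K_M'|\lesssim N^2$,
\[
 K_M*\mu(\theta)\le\tfrac23+O(1/\ell)+O(\ell^2\eta)\le\tfrac34
 \qquad(|\theta-\theta_*|\le1/N).
\]
These arcs lie in distinct gaps, and $\|K_M*\mu-1\|_2^2\le E/N$ by \eqref{defect}. There
are therefore $O(E)$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quadratic}]
We have $Q(v)=\sum_{|n|\ge2}e_{|n|}|\hat\mu_n|^2$, where
$e_n=q_n/(n^2-1)^2\gtrsim n^{-3}$. By (A3),
$e_n=\sum_{k=2}^7b_kn^{-k}+O(n^{-8})$, and either $b_2>0$ or $b_2=0<b_3$. Hence
\[
 w(t):=\sum_{k=2}^7\frac{b_kt^{k-1}}{(k-1)!}\gtrsim t^2\quad(0<t\le t_*),\qquad
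 p_n:=\int_0^{t_*}e^{-nt}w(t)\,dt=e_n+O(n^{-8})
\]
for some $t_*>0$. For $t>0$ put
\[
 P_t(\theta)=\sum_ne^{-|n|t+in\theta},\qquad
 S_t=\sum_{|k|<N}(N-|k|)e^{kt},\qquad G_t=\frac{NK_NP_t}{S_t}.
\]
The function $G_t$ is nonnegative and vanishes at $t_1,\dots,t_{N-1}$. Multiplying the
Fourier series gives
\[
 P_t(\theta)-G_t(\theta)=\sum_{|n|<N}d_{|n|}(t)e^{in\theta},\qquad
 d_n(t)=e^{-nt}\sum_{n<k<N}\frac{(N-k)e^{kt}}{S_t}\big(1-e^{-2(k-n)t}\big)\ge0 .
\]
Put $\Delta_n=|\hat\mu_n|^2-\mathbf 1_{N\Z}(n)$. Integrate $P_t(x-y)$ against
$\mu\otimes\mu$ and subtract the value for $v_N$. Since $\sum a_j=N$,
\begin{equation}\label{certificate}
 \sum_{n\ne0}e^{-|n|t}\Delta_n=\sum_{0<|n|<N}d_{|n|}(t)|\hat\mu_n|^2
 +\frac{G_t(0)}{N^2}\sum_j(a_j-1)^2+\frac1{N^2}\sum_{i\ne j}a_ia_jG_t(\theta_i-\theta_j).
\end{equation}
All terms on the right are nonnegative. We integrate this identity against $w$.

For $1/N\le t\le2/N$ we have $S_t\asymp N^2$ and
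$P_t(\theta)\gtrsim N/(1+N^2\theta^2)$. Thus
\[
 G_t(0)\gtrsim N,\qquad G_t(2\pi x/N)\gtrsim\frac{N\sin^2(\pi x)}{x^2(1+x^2)}\quad(x>0).
\]
The integral of $w$ over this interval is $\gtrsim N^{-3}$. The last two terms of
\eqref{certificate} therefore give a positive multiple of $N^{-4}$ times the last two sums
of \eqref{defect}.

For $2\le n\le N/2$, the resulting coefficient of $|\hat\mu_{\pm n}|^2$ in
$Q(v)-Q(v_N)$ is
\begin{equation}\label{coefficient}
 e_n-p_n+\int_0^{t_*}d_n(t)w(t)\,dt .
\end{equation}
Consider the probability weights $(N-|k|)e^{kt}/S_t$. Their mass on $k\ge3N/4$ increases
with $t$, is bounded below at $t=0$, and tends to one as $N\to\infty$ for fixed $t>0$.
Hence $d_n(t)\gtrsim1$ for $1/n\le t\le2/n$. It follows that \eqref{coefficient} is
$\gtrsim n^{-3}$ for $n_0\le n\le N/2$, with $n_0$ independent of $N$. For fixed $n<n_0$
we have $d_n(t)\to e^{-nt}$, so \eqref{coefficient} tends to $e_n>0$. Since
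$\hat\mu_{\pm1}=0$, we conclude that
\[
 Q(v)-Q(v_N)\ge cN^{-4}E-C\sum_{|n|>N/2}n^{-8}|\Delta_n| .
\]

It suffices to prove $|\Delta_n|\lesssim n^2E$, which makes the last sum $O(N^{-5}E)$.
This is clear if $E\ge1$. Otherwise rotate so that $\theta_0=0$. Lemma~\ref{gaps} gives
\[
 \max_j|\theta_j-t_j|+\frac1N\sum_j|a_j-1|\lesssim\sqrt E .
\]
If $N\nmid n$, then $|\hat\mu_n|\lesssim|n|\sqrt E$. If $N\mid n$, then
$|\Delta_n|=N^{-2}\sum_{i,j}a_ia_j(1-\cos n(\theta_i-\theta_j))\lesssim n^2E$.
\end{proof}

\section{Reparametrization and the nonlinear remainder}\label{sec:remainder}

When the defect is bounded, the remainder changes by much less than the second
variation. Throughout this section $E\le E_1$, and constants may depend on $E_1$.

\begin{theorem}[Remainder comparison]\label{remainder}
For large $N$, every $N$-profile with $E\le E_1$ satisfies
\[
 |\cR(v)-\cR(v_N)|\lesssim N^{-4-1/40}E .
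\]
\end{theorem}

\begin{lemma}[Reparametrization]\label{repar}
Let $0<\delta\le1/2$ and $I_j=[t_j,t_{j+1})$. For large $N$ there is a homeomorphism
$\varphi$ of $\T$, affine on each $I_j$, such that $\psi=\varphi'-1$ and
$u=v\circ\varphi-v_N$ satisfy $\|\psi\|_\infty\le\delta$ and
\begin{gather}
 \sum_j\big(\|\psi\|_{L^\infty(I_j)}+N\|u'\|_{L^\infty(I_j)}\big)^2
 +N^3\|u\|_\infty^2+N^4\|u\|_{1/2}^2\lesssim E,\label{sparse}\\
 N\|\bar u'\|_\infty+N^2\|\bar u\|_\infty\lesssim N^{-1/2}E,\qquad
 \bar u:=\frac1N\sum_ju(\cdot+t_j).\label{average}
\end{gather}
The constants may depend on $\delta$.
\end{lemma}

For $b\ge1$ consider complex pairs $X=(\psi,u)\in L^\infty\times\Lip$ with
$\int\psi=0$, normed by
\[
 \|X\|=\|\psi\|_\infty+b^{-1}\big(N\|u\|_\Lip+N^{3/2}\|u\|_{1/2}\big).
\]
For small real $X$ put $f(X)=\cR\big((v_N+u)\circ\varphi^{-1}\big)$, where
$\varphi'=1+\psi$. By rotation invariance, the additive constant in $\varphi$ is
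irrelevant, and $f$ is invariant under translation of $X$ by $t_j$.

\begin{lemma}[Complex bound]\label{complex}
There is $0<\rho<1$, independent of $b$, such that for $N\ge N(b)$ the function $f$
extends holomorphically to $\|X\|<2\rho$ and
\[
 |f(X)|\le C_bN^{-4+1/40}\big(1+N^2\|u\|_2\big)\qquad(\|X\|\le\rho).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{repar}]
Put $s_j=x_j-1$. By Lemma~\ref{gaps} we can fix an integer $\ell\lesssim1$ with
$\ell\ge\delta^{-2}\sum s_j^2$. Call $j$ \emph{exceptional} if $|s_i|>\delta$ for some
$|i-j|\le\ell$. There are $O(E)$ exceptional indices, and they form runs of length at
least $\ell$. On each run let $\psi_j$ be the mean of the $s_i$ over that run. Elsewhere
let $\psi_j=s_j$. Then
\[
 |\psi_j|\le\delta,\qquad\sum\psi_j=0,\qquad\sum\psi_j^2\lesssim E .
\]
Choose $\varphi$ with slope $1+\psi_j$ on $I_j$ so that $I_j':=\varphi(I_j)$ equals
$[\theta_j,\theta_{j+1})$ for every nonexceptional $j$. Put
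$\tilde v=v_N\circ\varphi^{-1}$ and $z=v-\tilde v$, so that $u=z\circ\varphi$.

\emph{High frequencies.} Inside $I_j'$ we have
$\tilde v''=-(1+\psi_j)^{-2}(1+\tilde v)$. At its left endpoint $\tilde v'$ jumps by
$(\pi/N)\big((1+\psi_{j-1})^{-1}+(1+\psi_j)^{-1}\big)$. The measure $\nu=z''+z$
therefore satisfies
\begin{equation}\label{nu}
 |\nu|(I_j')\lesssim\gamma_j/N,\qquad\sum\gamma_j^2\lesssim E .
\end{equation}
Here $\gamma_j=|\psi_{j-1}|+|\psi_j|+|a_j-1|$ for nonexceptional $j$. For exceptional
$j$ we take $\gamma_j=1$ and use Lemma~\ref{apriori}. With $M=\lfloor N/4\rfloor$, the
right side of \eqref{block} is
$\lesssim N^{-1}\sum_{i,j}\gamma_i\gamma_j(1+|i-j|)^{-2}\lesssim E/N$. Consequently
\[
 \sum_{|n|>M}n^2|\hat z_n|^2\lesssim N^{-3}E .
\]

\emph{Low frequencies.} By \eqref{defect},
$\sum_{|n|\le M}(1+|n|)|\hat v_n|^2\lesssim N^{-4}E$. For $\tilde v$ use the Jackson
kernel $W=K_M^2/\int K_M^2$. It has degree less than $N$, so $W*v_N=0$. It also satisfies
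$\hat W_n\gtrsim1$ for $|n|\le M$, and $W(\theta)\lesssim N(1+N|\theta|)^{-4}$ for
$|\theta|\le\pi$. Since $\|v_N'\|_\infty\lesssim1/N$,
\[
 |\tilde v(y)-v_N(y-\varphi(t_j))|\lesssim N^{-2}\sum_{|l-j|\le|i-j|}|\psi_l|
 \qquad(y\in I_i').
\]
Hence $|W*\tilde v|\lesssim N^{-2}\sum_l(1+|l-j|)^{-3}|\psi_l|$ on $I_j'$, and
\[
 \sum_{|n|\le M}|\widehat{\tilde v}_n|^2\lesssim\|W*\tilde v\|_2^2\lesssim N^{-5}E .
\]
The two frequency ranges together give
\[
 \|z\|_{1/2}^2\lesssim N^{-4}E,\qquad\|z\|_\infty^2+\|z'\|_2^2\lesssim N^{-3}E .
\]
On each arc,
\[
 \|z'\|_{L^\infty(I_j')}\lesssim N\int_{I_j'}|z'|+|\nu|(I_j')+\int_{I_j'}|z| .
\]
By \eqref{nu} and Cauchy--Schwarz, the squares sum to $O(N^{-2}E)$. Composition with the
uniformly bi-Lipschitz map $\varphi$ proves \eqref{sparse}.

\emph{The average.} The function $v_N$ has mean zero on each $I_j$, where $\varphi'$ is
constant. Thus $\int u\varphi'=\int v-\int v_N\varphi'=0$, and
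\[
 \Big|\int\bar u\Big|=\Big|\int u\psi\Big|\le\|u\|_2\|\psi\|_2\lesssim N^{-5/2}E,\qquad
 \|\bar u\|_\infty\lesssim N^{-5/2}E+N^{-1}\|\bar u'\|_\infty .
\]
If an exceptional index exists, then $E\gtrsim1$, and \eqref{sparse} gives
$N\|\bar u'\|_\infty\lesssim\sqrt{E/N}\lesssim N^{-1/2}E$. Otherwise, inside each $I_j$,
\[
 u''=-u-(2\psi_j+\psi_j^2)(1+v_N+u).
\]
Averaging and using $\sum\psi_j=0$ gives $\bar u''=-\bar u+O(E/N)$ inside $I_0$. By
Rolle's theorem $\bar u'$ has a zero there. So
$N\|\bar u'\|_\infty\lesssim\|\bar u\|_\infty+E/N$, and \eqref{average} follows for
large $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{complex}]
Subtract from the extension in (A1) its Taylor terms of degree at most two in $v$. The
result is holomorphic and is $O(\|v\|_\Lip^3)$ on a smaller ball. By (A2), it equals
$\cR(v\circ(\mathrm{id}+\xi)^{-1})$ for real arguments. Substitute $v=v_N+u$ and the
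primitive $\xi$ of $\psi$ with mean zero. This extends $f$ to a ball $\|X\|\le r_0$, with
$r_0\le1/2$ independent of $b$ once $N\ge N(b)$. On this ball $|f|\le C_bN^{-3}$.

For real $X$ in the same ball, \eqref{rem} and the bounds for $v_N$ in
Lemma~\ref{apriori} give the better estimate
\[
 |f(X)|\le C_bN^{-4}(1+N^2\|u\|_2).
\]
Choose $T>2$ so that, in the half-disk $\{|z|<T,\ \operatorname{Im}z>0\}$, the
semicircle has harmonic measure at most $1/40$ at $z=i$. Put $\rho=r_0/(1+T)$. Let
$X=X_1+iX_2$ with $X_1,X_2$ real and $\|X\|\le\rho$. The function
$z\mapsto f(X_1+zX_2)$ is bounded by $C_bN^{-3}$ on the half-disk and by
$C_b(1+T)N^{-4}(1+N^2\|u\|_2)$ on its diameter. Apply the two-constants theorem at
$z=i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{remainder}]
We may assume $E>0$. Let $X=(\psi,u)$ be given by Lemma~\ref{repar} with
$\delta=\rho/4$. Then $f(X)=\cR(v)$ and $f(0)=\cR(v_N)$. Put
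$H=\lfloor N^{1/10}\rfloor$. By \eqref{sparse}, the set
\[
 S=\big\{j:\|\psi\|_{L^\infty(I_j)}+N\|u'\|_{L^\infty(I_j)}>H^{-2}\sqrt E\big\}
\]
has $O(H^4)$ elements. Since $H|S|^2<N$ for large $N$, we can successively choose $H$
pairwise disjoint translates of $S$ in $\Z/N\Z$. Let $\tau_1,\dots,\tau_H$ be the
corresponding translations of functions.

For $|\omega_k|=1$ put $Y=\sum_k\omega_k\tau_kX$. On each $I_j$, at most one summand
comes from $S$. Thus \eqref{sparse} gives
\[
 \|Y\|\le\|\psi\|_\infty+CH^{-1}\sqrt E+Cb^{-1}(1+HN^{-1/2})\sqrt E ,
\]
with $C$ independent of $b$. Fix $b$ large and then take $N$ large. It follows that
\[
 \|Y\|\le r:=\min\{\rho/2,\,C'\sqrt E\},\qquad r\asymp\sqrt E .
\]

Write $f=\sum_{m\ge0}f_m$ in homogeneous polynomials. Each $f_m$ is invariant under the
$\tau_k$. Put $M=C_bN^{-4+1/40}$. Cauchy's estimate and Lemma~\ref{complex} give, for any
pair $Z$ with second component $u_Z$ and any $s>0$ with $\|Z\|\le s$,
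\begin{equation}\label{cauchy}
 |f_m(Z)|\le M(s/\rho)^m\big(1+(\rho/s)N^2\|u_Z\|_2\big).
\end{equation}
For $m\ge2$ let the $\omega_k$ be independent and uniform on the $m$th roots of unity.
Then $\mathbb E(\omega_{k_1}\cdots\omega_{k_m})$ is one if all indices agree and zero
otherwise. Also $\mathbb E(\omega_k\bar\omega_l)=0$ for $k\ne l$. Expanding $f_m$
multilinearly and using \eqref{sparse}, we obtain
\[
 \mathbb Ef_m(Y)=Hf_m(X),\qquad
 N^2\,\mathbb E\|u_Y\|_2\le\sqrt H\,N^2\|u\|_2\lesssim\sqrt H\,r .
\]
Now \eqref{cauchy} gives
\[
 \sum_{m\ge2}|f_m(X)|\lesssim MH^{-1/2}\sum_{m\ge2}(r/\rho)^m\lesssim MN^{-1/20}E .
\]
For $m=1$, averaging over all $N$ translations gives $f_1(X)=f_1(0,\bar u)$. By
\eqref{average} and interpolation,
$\|(0,\bar u)\|+N^2\|\bar u\|_2\lesssim N^{-1/2}E$. Hence
$|f_1(X)|\lesssim MN^{-1/2}E$ by \eqref{cauchy}. Adding the two bounds proves the
theorem.
\end{proof}

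\section{The local comparison and the main theorems}\label{sec:main}

The preceding estimates give a comparison in a neighborhood of the disk that does not
shrink with $N$. We deduce Theorem~\ref{main} and then verify its hypotheses for
eigenvalues.

\begin{theorem}[Local comparison]\label{local}
Let $F$ be admissible and nondegenerate. There is $\varepsilon>0$ such that, for large
$N$, every $N$-profile with $\|v\|_\Lip\le\varepsilon$ satisfies
\[
 F(v)-F(v_N)\ge\tfrac12c_*N^{-4}E .
\]
\end{theorem}

Call an eigenvalue of $D$ \emph{pure} if its eigenspace is spanned by
$U(r)e^{\pm im\theta}$ for a single $m\ge0$. It continues to one or two eigenvalues of
$\Omega_v$.

\begin{theorem}[Admissibility]\label{admissible}
Every real-analytic function of finitely many of the following quantities, evaluated on
$\Omega_v$, is admissible:
\begin{enumerate}
\item[(a)] the area and the perimeter;
\item[(b)] symmetric polynomials in the continuations of a pure Dirichlet, Robin or
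Steklov eigenvalue, where the Robin parameter may depend analytically on the perimeter;
\item[(c)] the tone $\Gamma$, in the Euclidean plane.
\end{enumerate}
\end{theorem}

\begin{lemma}[Double eigenvalues]\label{double}
Let $\lambda^-\le\lambda^+$ continue a pure eigenvalue $\lambda^0$ with $m=1$. Suppose
that for each $n\ge2$ there is an analytic family $v_t=t\cos n\theta+O(t^2)$ of even
functions, with $v_{-t}=v_t(\cdot+\pi/n)$, such that
\[
 \lambda^-(\Omega_{v_t})\le\lambda^0-cnt^2+O_n(t^3),
\]
where $c>0$ is independent of $n$. Then $\cJ=-\lambda^-$ satisfies \textup{(H2)}.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{local}]
Use the notation of Lemma~\ref{apriori} and put $y=B^{1/3}A^{-1/4}$. Then
\[
 y^4\lesssim\frac{N^{-4}+e^{4/3}}{N^{-4}+e}\le\frac1{1+E}+e^{1/3}.
\]
Since $\|v'\|_4^2\le\|v'\|_\infty\|v'\|_2$, estimate \eqref{rem} gives
\begin{equation}\label{large}
 |\cR(v)|\lesssim A(y^3+y+y^2)\lesssim N^{-4}(1+E)\big((1+E)^{-1/4}+e^{1/12}\big).
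\end{equation}
In particular $\cR(v_N)=O(N^{-4})$. Also $e\lesssim\varepsilon^2+N^{-2}$. We can
therefore fix $\varepsilon$ small and $E_1$ large so that
$|\cR(v)-\cR(v_N)|\le\frac12c_*N^{-4}E$ whenever $E\ge E_1$ and $N$ is large.
Theorem~\ref{remainder} gives the same bound for $E\le E_1$. Now apply
Theorem~\ref{quadratic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By (H2) and \eqref{large},
\[
 \cJ(R_N)=F(v_N)=\cJ(D)+2\sum_{k\ge1}\frac{q_{kN}}{(k^2N^2-1)^2}+O(N^{-4}).
\]
This proves \eqref{asym}. Suppose that, for infinitely many $N$, some $P_N\in\cK$ with at
most $N$ sides is not congruent to $R_N$ and has $\cJ(P_N)\le\cJ(R_N)$. By (H1) we may
assume $P_N\to D$.

For $x$ near the origin, let $T_x$ be the isometric translation along the geodesic from
$0$ to $x$. Let $w_{N,x}$ be the reciprocal of the radial function of $T_xP_N$. The maps
$x\mapsto(\widehat{w_{N,x}})_1$ converge uniformly to the corresponding map for $D$. That
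map vanishes at $0$ and has invertible differential there. By degree theory there are
$x_N\to0$ for which $w=w_{N,x_N}$ has $\hat w_1=0$.

On each side $w''+w=0$, and at each vertex $w'$ jumps upward by convexity. Thus
$v=w/\hat w_0-1$ is an $N$-profile with $\Omega_v=T_{x_N}P_N$. Since $v\to0$ uniformly and
$v''\ge-2$, we have $\|v\|_\Lip\to0$. By (H2), $F(v)\le F(v_N)$. Theorem~\ref{local}
forces $E=0$, so $P_N$ is congruent to $R_N$, a contradiction.
\end{proof}

Analyticity of symmetric functions of eigenvalues is known, see \cite{LL}, and expansions
like (A2) are familiar from stability theory \cite{Fu,DL}. We prove the precise form
needed here.

\begin{proof}[Proof of Theorem~\ref{admissible}]
\emph{Pullback.} Each problem has the form $\mathfrak a_\lambda(U,\cdot)=0$ for a
symmetric Fredholm form that involves at most first derivatives. For the Laplacian this
is the usual weak formulation. For the plate take the form associated with
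\[
 \int_\Omega|\nabla p|^2+2q\operatorname{curl}p+2\nabla h\cdot(\nabla u-p)-\lambda u^2,
 \qquad U=(p,q,h,u)\in(H^1_0)^2\times(L^2/\R)\times H^1_0\times H^1_0 .
\]
At $\lambda=0$ it is invertible, by solvability of the Stokes and Dirichlet problems. Its
kernel corresponds bijectively to the solutions $u\in H^2_0$ of $\Delta^2u=\lambda u$,
with $p=\nabla u$. In every case, at the given eigenvalue $\lambda^0$ of $D$, the kernel
is spanned by functions $U_i$ smooth on $\overline D$. The form
$\partial_\lambda\mathfrak a$ is negative definite on this kernel.

Let $\mathcal Ev(r,\theta)$ be the mollification of $v$ at scale $1-r$, cut off near
$r=0$. The operator $\mathcal E$ is bounded from $\Lip(\T)$ to $\Lip(D)$ and from
$H^{1/2}(\T)$ to $H^1(D)$. Pull the form back to $D$ by
\[
 (r,\theta)\longmapsto\frac{(1+s)r}{1+\mathcal Ev}
 \big(\cos(\theta+\xi(\theta)),\sin(\theta+\xi(\theta))\big),
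\]
where $s$ is a dilation parameter. Let $z$ denote $s$ together with the change in the
Robin parameter. The interior coefficients and the boundary density are holomorphic
$L^\infty$-valued functions of $(\xi,v,z,\lambda)$. The Schur complement $\mathsf S$ of
the form on the span of the $U_i$ is therefore holomorphic. For real data, the zeros in
$\lambda$ of $\det\mathsf S$ are the continued eigenvalues. Their power sums are
holomorphic by the residue theorem, and so are the area and the perimeter. The size
constraint determines $s$ by the implicit function theorem. This proves (A1).

\emph{A weaker norm.} Set $\xi=0$. The boundary density depends on $v'$ only through
$k=(v')^2$. Treat $k\in L^\infty$ as an independent variable, and put
\[
 y=(v,k,z),\qquad\|y\|=\|v\|_\Lip+\|k\|_\infty+|z|,\qquad
 [y]=\|v\|_{1/2}+\|k\|_2+|z| .
\]
Call a holomorphic function $G(y)$ \emph{tame} if $G(y)=G(0)+G_1(y)+O([y]^2)$ for small
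$\|y\|$, with $G_1$ linear and $|G_1(y)|\lesssim[y]$. Area and perimeter are tame.
Tameness is preserved under analytic functions, under substitution of tame functions for
components of $z$, and under solving the size constraint.

Put $\eta=\lambda-\lambda^0$, and let $\mathfrak b$ be the difference between the
pulled-back form and its value at $(y,\eta)=0$. Since the $U_i$ are smooth,
$\mathfrak b(U_i,\cdot)$ has dual norm $O([y]+|\eta|)$. Likewise
$\mathfrak b(U_i,U_j)$ is linear in $(y,\eta)$ up to $O([y]^2+|\eta|^2)$. In a suitable
basis, therefore,
\[
 \mathsf S=-\eta\,\mathrm{Id}+\mathsf S_1(y)+O([y]^2+|\eta|^2),
\]
with $\mathsf S_1$ linear and $O([y])$. By Rouch\'e's theorem the zeros $\eta_i$ of
$\det\mathsf S$ lie inside a circle $|\eta|=C[y]$. Integrating
$\log\det(-\mathsf S/\eta)$ over this circle gives
$\sum\eta_i=\operatorname{tr}\mathsf S_1(y)+O([y]^2)$. The higher power sums are
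$O([y]^2)$.

Thus each functional in the theorem has the form $F(v)=G(v,(v')^2)$ with $G$ tame and
rotation invariant. By Cauchy's estimate along complex lines, the quadratic part of $G$ is
$O([y]^2)$, and the terms of higher degree sum to $O(\|y\|[y]^2)$. The linear part is a
combination of $\hat v_0$ and $\hat k_0$. The quadratic part consists of three Fourier
multipliers $G_{vv}$, $G_{vk}$ and $G_{kk}$. Put the terms with $\hat k_0$ and $G_{vv}$
into $Q$, so that $q_n=O(n^2)$. Since $\|k\|_2=\|v'\|_4^2$, estimate \eqref{rem} follows
once the symbol of $G_{vk}$ is shown to be bounded.

\emph{The symbols.} It remains to check this bound and (A3). At frequency $n\ne0$ all
first variations of the basic quantities vanish. By the chain rule it suffices to treat
each of them separately, with $z=0$. Area and perimeter are explicit. The plate does not
involve $k$, and its symbol is computed in Lemma~\ref{plate}.

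For the Laplacian take $v=t\cos n\theta$ with $n$ large. By symmetry the continued
eigenvalues coincide, and we follow the eigenfunction $u_0+tu_1+\cdots$ in the rotation
class of $e^{im\theta}$. Use conformal polar coordinates, with metric
$\varrho(r)^2|dx|^2$. Let $V_n(r)e^{in\theta}$ be the regular solution of the interior
equation. The function $d=rV_n'/V_n-n$ satisfies
\[
 rd'+2nd+d^2=-\lambda^0r^2\varrho^2,\qquad d(0)=0 ,
\]
with zero right side for the Steklov problem. Iteration shows that
$\beta_n=V_n'(1)/V_n(1)=n+O(1/n)$ has a complete expansion in powers of $1/n$.

The function $u_1$ has frequencies $m\pm n$. Its Robin data are polynomials of degree at
most one in $n$; in the Dirichlet case its boundary values have amplitudes independent of
$n$. Hence $u_1=O(1)$ on $\partial D$. The derivative of the eigenvalue with respect to
$k$ is the integral of $k$ against the squared modulus of the normalized eigenfunction,
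times a smooth function of $v$. The $t$-derivative of this density is $O(1)$, which
bounds the symbol of $G_{vk}$. Finally, the solvability condition at order $t^2$
expresses $q_n$ as a polynomial in $n$, $\beta_{n\pm m}$ and
$(\beta_{n\pm m}+\mathrm{const})^{-1}$. This gives (A3).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{double}]
For $\Lambda\ge0$ put
\[
 F=-\tfrac12(\lambda^-+\lambda^+)+\Lambda(\lambda^+-\lambda^-)^2 .
\]
This is admissible by Theorem~\ref{admissible}, and $F\le-\lambda^-$ near the disk. If
$v$ has period $2\pi/n$ with $n\ge3$, rotation acts irreducibly on the real
two-dimensional spectral subspace. Then $\lambda^-=\lambda^+$ and $F=-\lambda^-$.

Constant profiles give $\Omega_v=D$, so $F$ has no linear term, and
$F(v_t)=F(0)+q_nt^2/2+O(t^3)$. Hence $q_n\ge2cn$ for $n\ge3$. For $n=2$, the eigenvalues
with even and odd eigenfunctions are analytic in $t$ and are exchanged by $t\mapsto-t$.
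Their difference is therefore $\gamma t+O(t^3)$. If $\gamma=0$, the hypothesis gives
$q_2>0$. If $\gamma\ne0$, then $q_2>0$ for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{applications}]
Hypothesis (H2) follows from Theorem~\ref{admissible}, Lemma~\ref{double} and
Appendix~\ref{app}. We check (H1). Under Hausdorff convergence of convex domains to a
convex domain, the Robin and Steklov eigenvalues are upper semicontinuous, by the use of
smooth trial functions. The tone $\Gamma$ is continuous, by monotonicity and scaling. By
Blaschke's theorem it suffices to exclude degeneration of a sequence as in (H1) and to
know that the disk is the only optimizer.

(i) Weinstock's argument \cite{W} gives $\sigma_1L\le2\pi$ for a simply connected
Lipschitz domain with any smooth conformal metric. Equality requires a conformal
parametrization $g$ by the unit disk with constant boundary length density. Since
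$L\ge L(D)$ on $\cK$, the sequence has $L(\Omega_k)\to L(D)$. Its diameters are thus
bounded. On the sphere, $L(D)<2\pi$ keeps every limit in an open hemisphere. The limit is
not a segment, since a fixed smooth trial function would then give $\sigma_1\to0$.

The limit therefore attains equality. Write its metric, pulled back by $g$, as
$e^{2w}|dx|^2$, so that $-\Delta w=\kappa e^{2w}$ with $\kappa\in\{-1,0,1\}$. Lipschitz
domains are Smirnov domains \cite[Chapter~7]{Po}, so $\log|g'|$ is the Poisson integral
of its boundary values. Hence $w$ is continuous on the closed disk and constant on its
boundary. It is radial, by uniqueness if $\kappa\le0$ and by moving planes \cite{BN} if
$\kappa=1$. So the limit is a geodesic disk.

(ii) Freitas and Laugesen proved that the disk uniquely maximizes
$\lambda_2(\Omega;2\pi a/L)$ among Lipschitz Jordan domains of area $\pi$ for $|a|\le1$
\cite{FL1}. They proved the same for $\lambda_2(\Omega;a)$ when $-3/2\le a\le0$
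\cite{FL2}. Suppose that the diameter $\ell$ tends to infinity, and place a diameter on
the $x$-axis. By concavity, the vertical chords have length at least $2\pi/(3\ell)$ on an
interval of length $\ell/3$. Take two trial functions of $x$, varying on the scale
$\ell$, with disjoint supports in this interval. Since $L\ge2\ell$, they give
\[
 \limsup\lambda_2\le3\max\{a,0\}.
\]
This excludes degeneration, because $\lambda_2(D;a)>0$ for $a>-1$ and
$\lambda_2(D;a)\ge\mu_1(D)>3$ for $a\ge0$.

(iii) By \cite{Sz}, the disk uniquely minimizes $\mu_1^{-1}+\mu_2^{-1}$ among simply
connected domains of given area. Along a degenerating sequence $\mu_1\to0$, as just
shown.

(iv) By \cite{Na,AB}, the disk uniquely minimizes $\Gamma$ among planar domains of given
area. Along a degenerating sequence the width tends to zero, so $\Gamma\to\infty$.
\end{proof}

\appendix
\section{Second variations at the disk}\label{app}

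Conformal trial functions give nondegeneracy for the Laplacian, and separation of
variables gives it for the plate. In a conformal chart in which $D$ is the unit disk, let
$\Omega^t$ be the image of $D$ under $z+tz^{n+1}$, dilated to the size of $D$. Its profile
has the form required in Lemma~\ref{double}, after multiplying $t$ by a nonzero constant
independent of $n$. Below, $n\ge2$ and $c>0$ is independent of $n$.

\begin{lemma}[Steklov eigenvalue]\label{steklov}
In case \textup{(i)}, $\sigma_1(\Omega^t)\le\sigma_1(D)-cnt^2+O_n(t^3)$.
\end{lemma}

\begin{lemma}[Robin and Neumann eigenvalues]\label{robin}
In both parts of case \textup{(ii)}, the eigenvalue on $\Omega^t$ is at most
$\lambda_2(D;a)-cnt^2+O_n(t^3)$. In case \textup{(iii)}, $\mu_1^{-1}+\mu_2^{-1}$ exceeds
its value on $D$ by at least $cnt^2+O_n(t^3)$.
\end{lemma}

\begin{lemma}[Clamped plate]\label{plate}
Let $D$ be the Euclidean unit disk, $k=\Gamma(D)^{1/4}$, and $j_{n,l}$ the positive
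zeros of $J_n$. At fixed area, the symbol of $\Gamma$ is
\[
 q_n=c(B_n-B_1),\qquad B_n^{-1}=\sum_{l\ge1}\frac{2j_{n,l}^2}{j_{n,l}^4-k^4}.
\]
It satisfies \textup{(A3)} and is nondegenerate.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{steklov}]
The conformal factor is proportional to $(1+\chi r^2)^{-1}$ with $|\chi|<1$. The
normalized boundary length of $\Omega^t$ pulls back to a probability density
\[
 1+\rho_nt\cos n\theta+O(t^2),\qquad\rho_n=n+\frac{1-\chi}{1+\chi}>n .
\]
The function $e^{i\theta}(1+t\cos n\theta)$ has mean zero for this density, by symmetry.
Its harmonic extension has energy $2\pi(1+nt^2/2)$. Therefore
\[
 \frac{\sigma_1(\Omega^t)L(\Omega^t)}{2\pi}
 \le\frac{1+nt^2/2}{1+(\rho_n+1/2)t^2+O(t^3)}\le1-\frac{nt^2}2+O(t^3).
\]
Now use $L(\Omega^t)\ge L(D)$ and $\sigma_1(D)L(D)=2\pi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{robin}]
For $|a|<1$, the eigenvalue $k^2=\lambda_2(D;a)>0$ is pure, with eigenfunctions
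$g(r)e^{\pm i\theta}$, where $g(r)=J_1(kr)$ and $k<j_{1,1}$ \cite{FL1}. Transplant
$ge^{i\theta}$ conformally to $\Omega^t$. By symmetry it is orthogonal to the first
eigenfunction. Its Dirichlet integral is unchanged. Its boundary term is unchanged when
the parameter is $2\pi a/L$, and does not increase when the parameter is $a\le0$. Its
mass is
\[
 \int_Dg^2\,\frac{1+(n+1)^2t^2r^{2n}}{1+(n+1)t^2}\,dx
 =\int_Dg^2\,dx+(n+1)\gamma_nt^2+O(t^4),
\]
where
\[
 \gamma_n=(n+1)\int_D(g^2-M)r^{2n}\,dx,\qquad
 M=\frac1\pi\int_Dg^2\,dx=g(1)^2\Big(1-\frac{1-a^2}{k^2}\Big).
\]
The last identity is Lommel's integral combined with $g'(1)=-ag(1)$. Since $g$ is
unimodal, $g(0)=0$ and $g(1)^2>M$, the function $g^2-M$ changes sign once, from negative
to positive. Hence $\gamma_n>0$. Also $\gamma_n\to\pi(g(1)^2-M)>0$, so
$\inf_n\gamma_n>0$. This proves the first assertion.

For $a=0$, the real and imaginary parts of the trial function have mean zero and equal
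Dirichlet integrals, and their gradients are orthogonal. The sum of their reciprocal
Rayleigh quotients is thus a lower bound for $\mu_1^{-1}+\mu_2^{-1}$. The same formula
for the mass gives the second assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{plate}]
Consider the boundary $r=1+t\eta$ with $\eta=\cos n\theta$, $n\ge1$. Expand the
eigenfunction as $u_0+tu_1+t^2u_2+\cdots$ and the eigenvalue as $k^4+t^2\Gamma_2+\cdots$.
Primes denote radial derivatives at $r=1$. The boundary conditions give
\[
 u_1=0,\qquad u_1'=-u_0''\eta,\qquad u_2=\tfrac12u_0''\eta^2,\qquad
 u_2'=-u_1''\eta-\tfrac12u_0'''\eta^2 .
\]
The function $u_1$ is a multiple of
$\big(J_n(kr)/J_n(k)-I_n(kr)/I_n(k)\big)\cos n\theta$. By the partial fraction expansions
of Bessel quotients,
\[
 \frac{u_1''+u_1'}{u_1'}=\frac{2k}{J_{n+1}(k)/J_n(k)+I_{n+1}(k)/I_n(k)}=B_n .
\]
Green's formula now gives
\[
 \Gamma_2\int_Du_0^2\,dx=\int_{\partial D}\big(u_0''u_2'-(\Delta u_0)'u_2\big)\,ds
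 =\pi(u_0'')^2B_n+\mathrm{const},
\]
where $u_0''\ne0$ and the constant is independent of $n$. Passing to the variable $v$ and
restoring the area add further constants. Translation invariance gives $q_1=0$, which
proves the formula for $q_n$.

Since $k=3.196\ldots<j_{1,1}$ and $j_{n,l}$ increases with $n$, the sequence $B_n$ is
strictly increasing. The power series of $J_n$ and $I_n$ show that $B_n=2n+O(1)$ has a
complete expansion in powers of $1/n$.
\end{proof}

\end{document}
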